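\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BH}{{\mathbb H}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\supp}{\operatorname{supp}}
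\title{Kobayashi geodesics of bounded area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that only finitely many curves of genus $q$ with $n$ marked points underlie a Kobayashi geodesic in a moduli space $\sA_g$ of abelian varieties. The marked points are the cusps and the orbifold points. No bound is imposed on $g$, on the trace field or on the orders of the orbifold points. The theorem holds for all Fuchsian groups with a modular embedding, and so covers the Teichm\"uller curves of all genera at once.

Hence in an infinite family of bounded area essentially only the cone angles can vary. For trace fields of bounded degree over $\Q^{\rm ab}$ we show that the possible angles are given by finitely many rational affine subspaces.
\end{abstract}
\maketitle

\section*{Introduction}
Let $Y$ be a compact Riemann surface of genus $q$ and let $Y_0$ be the complement of $n$ points. A morphism $Y_0\to\sA_g$ is a Kobayashi geodesic if its lift to the universal coverings is an isometric embedding for the Kobayashi metrics. M\"oller and Viehweg \cite{MV10} characterized these curves by the presence of a maximal Higgs factor in the variation of Hodge structures, and they asked which of them exist. Shimura curves, Teichm\"uller curves \cite{Moe06} and the quotients by triangle groups \cite{CW90} are examples. Stover \cite{St25} found further compact ones on ball quotients.

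Our purpose is a finiteness theorem for all of these curves together. The property depends only on the commensurability class of the uniformizing group. So we allow this group to have torsion, and we count the orbifold points among the $n$ marked points. Theorem~\ref{main} says that the pointed curves which occur form a \emph{finite} subset of $M_{q,n}$, although $g$ and the orders of the orbifold points are arbitrary. In particular the Kobayashi geodesics of bounded area live on finitely many Riemann surfaces. The triangle groups show that one cannot count groups instead of curves.

The earlier finiteness theorems known to us bound the size of the variation of Hodge structures, or the number of its non-unitary factors. Faltings \cite{Fa83} and Deligne \cite{De87} fix both $Y_0$ and $g$. Borel \cite{Bo81} treats arithmetic groups of bounded area. Smillie and Weiss \cite{SW10} treat Teichm\"uller curves of bounded area in a fixed $M_g$. The closest result is due to Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT}: there are finitely many groups with a modular embedding if both the area and the number of unbounded Galois conjugates are bounded. Without such a bound, the case of a sphere with four cusps is settled by Baldi and Lam \cite[Theorem 4.5]{BL26}.

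When the degree of the trace field grows, the uniformizing representation is a negligible part of its Galois orbit. We therefore study the limit distribution $\mu$ of the orbits in the character variety. Like the measures considered by Smith \cite{Sm24}, it satisfies $\int\log|P|\,d\mu\ge0$ for integral polynomials $P$. We show that infinitely many geodesics would give an algebraic family of curves on which all points of the support of $\mu$ are variations of Hodge structures. This is an algebraicity statement for a non-abelian Hodge locus in the sense of Simpson \cite{Si97}. For a single real representation such statements fail, by Hu and Zuo \cite{HZ26}.

The pseudo-Anosov elements in the monodromy of this family define Green functions which vanish on the support of $\mu$. Arakelov geometry forces linear relations among them. At a Fuchsian point they are lengths of laminations, and these satisfy no such relations. Green functions and heights of this kind were studied on Markov surfaces, in connection with quasi-Fuchsian groups, by Cantat \cite{Ca09} and Abboud \cite{Ab24}.

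In Section~\ref{angles} we fix the curve and determine the structure of the set of possible cone angles. There we do need a hypothesis, namely a bound for the degree of the trace field over the maximal abelian extension $\Q^{\rm ab}$.

\section{The finiteness theorem}\label{statement}
Fix $q,n$ with $\chi:=2q-2+n>0$. Let $\pi$ be the fundamental group of a surface of genus $q$ with $n$ punctures, and let $c_1,\dots,c_n$ be loops around the punctures. We write $\sT$ for the Teichm\"uller space and $\Mod$ for the pure mapping class group. For $Y\in\sT$ the punctured curve is $Y_0$.

Let $X$ be the $\SL_2$-character variety of $\pi$ over $\Q$, and let $t_\gamma$ be the trace function of $\gamma\in\pi$. We embed $X$ in an affine space by trace functions $t_1,\dots,t_N$ such that every $t_\gamma$ lies in $\Z[t]=\Z[t_1,\dots,t_N]$. Then $\Mod$ acts by integral polynomial maps, with $t_\gamma(h^{-1}x)=t_{h\gamma}(x)$. We put
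$$\psi=\tfrac12\log\big(1+\textstyle\sum|t_i|^2\big).$$

\begin{definition}
For $Y\in\sT$ let $H(Y)\subset X(\R)$ consist of the characters of all representations in ${\rm SU}(2)$, and of those representations in $\SL_2(\R)$ which admit an equivariant holomorphic map $p:\widetilde Y_0\to\BH$.
\end{definition}

By the Schwarz lemma $p$ does not increase distances. By Montel's theorem $H(Y)$ is compact, and the condition $x\in H(Y)$ is closed in $\sT\times X(\R)$. Moreover $H(hY)=hH(Y)$ for $h\in\Mod$.

Let $\Gamma\subset{\rm PSL}_2(\R)$ be a lattice of \emph{type $(q,n)$}, i.e.\ the quotient $\BH/\Gamma$ has genus $q$ and altogether $n$ cusps and orbifold points. After a choice of marking, the underlying pointed curve is a point $Y\in\sT$, and the surjection $\pi\to\Gamma$ lifts to $\SL_2(\R)$. We call the character $x$ of such a lift \emph{uniformizing}. It is irreducible, no $c_i$ is mapped to $\pm1$, and $|t_\gamma(x)|>2$ for every essential non-peripheral simple closed curve $\gamma$. The \emph{trace field} is $\Q(x)$.

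\begin{definition}
$\Gamma$ has a \emph{modular embedding} if the coordinates of $x$ are algebraic integers and all Galois conjugates of $x$ lie in $H(Y)$.
\end{definition}

This is the notion of \cite{CW90,SSW00}, with anti-holomorphic maps allowed as in \cite{St25}. Indeed, characters do not distinguish the two half planes, and $p$ extends across the elliptic fixed points. The next lemma is well known.

\begin{lemma}\label{modemb}
A lattice $\Gamma$ which is commensurable with the uniformizing group of a Kobayashi geodesic in some $\sA_g$ has a modular embedding.
\end{lemma}
\begin{proof}
Let $\rho$ be a representation with character $x$ and let $\W$ be the complex variation of Hodge structures on the geodesic. By \cite[Theorem 1.3 and Lemma 1.1]{MV10}, on an \'etale covering $\W$ contains the tensor product of the uniformizing local system with a unitary one. So on a normal subgroup $\Gamma'\subset\Gamma$ of finite index, ${\rm ad}\,\rho$ is a direct factor of ${\rm End}(\W)$. The latter is defined over $\Z$. Hence $x$ is integral, and each conjugate ${\rm ad}\,\rho^\sigma$ is an irreducible direct factor as well.

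Such a factor carries a polarized variation of Hodge structures, unique up to a shift \cite[1.13]{De87}. We choose the shift for which the Lie bracket is a morphism. If only the type $(0,0)$ occurs, then $\rho^\sigma$ is unitary. Otherwise the smallest step of the Hodge filtration is a line of nilpotent matrices. Their kernel defines a holomorphic map to a disc in $\BP^1$ preserved by $\Gamma'$. By uniqueness this map is equivariant for $\Gamma$.
\end{proof}

\begin{theorem}\label{main}
Only finitely many points of $M_{q,n}$ underlie a lattice of type $(q,n)$ with a modular embedding.
\end{theorem}

A bound for the area bounds $q$ and $n$. A lattice is determined by its pointed curve and the orders of the marked points. Together with Lemma~\ref{modemb} and \cite{Moe06} this gives:

\begin{corollary}
For each $V>0$, the Kobayashi geodesics of area at most $V$ in all the $\sA_g$, and in particular the Teichm\"uller curves of area at most $V$ in all the $M_g$, have only finitely many underlying pointed curves. In each signature there are finitely many conjugacy classes of lattices with a modular embedding.
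\end{corollary}

It remains to say which orders $m_i\in\{2,3,\dots,\infty\}$ occur on a given curve.

\begin{theorem}\label{linear}
Fix $Y\in M_{q,n}$ and $D\ge1$. There is a finite union $A$ of affine subspaces of $\R^n$, defined over $\Q$, such that for a lattice $\Gamma$ with underlying curve $Y$ and orders $m_1,\dots,m_n$ the following conditions are equivalent:
\begin{enumerate}
\item[a.] $\Gamma$ has a modular embedding and $[\Q^{\rm ab}(x):\Q^{\rm ab}]\le D$.
\item[b.] $(1/m_1,\dots,1/m_n)\in A$.
\end{enumerate}
\end{theorem}

In Sections~\ref{locus} and~\ref{limits} we construct the family of curves mentioned in the introduction. Sections~\ref{green} and~\ref{zero} deal with Green functions. The proof of Theorem~\ref{main} is completed in Section~\ref{lengths}. The proof of Theorem~\ref{linear}, in Section~\ref{angles}, is independent of it. Throughout, $C$ denotes constants whose value may change.

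\section{The Hodge locus of a character}\label{locus}
We cover $\overline M_{q,n}$ by finitely many plumbing charts. Each of them is a family of stable pointed curves over a polydisc with coordinates $(u,s_1,\dots,s_r)$. It is glued along collars from a thick part, which depends only on $u$, and from necks $\{z_jz_j'=s_j,\ |z_j|,|z'_j|<1\}$. We shrink the polydiscs to relatively compact ones which still cover. If all $s_j\neq0$, a choice of $\log s_j$ with imaginary part in $(-2\pi,2\pi)$ determines a marking. In this way we get an open set $\sS\subset\sT$ with $\Mod\cdot\sS=\sT$. The core curves of the necks are denoted by $\gamma_j$.

\emph{Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$, where on $\sS$ we use the coordinates $(u,\log s_j)$. We need the following facts.
\begin{enumerate}
\item[(D1)] A definable set is a finite union of connected real analytic submanifolds \cite{DM94}.
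\item[(D2)] A Hausdorff limit of compact sets of dimension $<d$ from a bounded definable family is definable of dimension $<d$ \cite{vdD05}.
\item[(D3)] A closed definable complex analytic subset of a quasi-projective variety is algebraic \cite{PS09}.
\end{enumerate}
By (D1), applied to the regular locus, a closed definable analytic subset of $\sS$ has finitely many irreducible components. So an arbitrary intersection of such subsets is already the intersection of finitely many of them.

Let $W\subset X$ be closed and irreducible over $\Q$, and assume that it contains a uniformizing character. Let $W^\circ$ be the dense open set of smooth points $x$ of $W$ with the following properties: $x$ is irreducible, no $c_i$ has monodromy $\pm1$, one has $t_{\gamma_j}(x)^2\ne4$ for all necks of all charts, and $t_{c_i}(x)^2\neq4$ unless $t_{c_i}^2=4$ on $W$.

\begin{proposition}\label{definable}
Let $x\in W^\circ(\R)$.
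\begin{enumerate}
\item[a.] $\sY_x=\{Y\in\sT;\ x\in H(Y)\}$ is a closed complex analytic subset of $\sT$.
\item[b.] For a small semi-algebraic open neighborhood $U$ of $x$ in $W^\circ(\R)$ the set $I=\{(Y,y)\in\sS\times U;\ y\in H(Y)\}$ is definable.
\end{enumerate}
\end{proposition}
\begin{proof}
If $x$ is unitary, so are its real neighbors, and there is nothing to show. Otherwise we choose representations $\rho_y$, holomorphic in $y\in W(\C)$ near $x$ and real for real $y$. Up to conjugation in $\SL_2(\R)$ there are two choices, which we treat separately.

If $\rho_x(c_i)$ is hyperbolic, or conjugate to $\xi\mapsto\xi-1$, there is no equivariant map for $y$ near $x$. So we may assume that $\rho_y(c_i)$ is a rotation $\xi\mapsto e^{2\pi i\theta_i}\xi$ of the unit disc with $0<\theta_i<1$, or the translation $\xi\mapsto\xi+1$ of $\BH$, in which case we put $\theta_i=0$. Let $z$ be a coordinate at the puncture. We extend the flat $\BP^1$-bundle of $\rho_y$ to a ruled surface $\Pi\to Y$ by means of the fibre coordinate
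$$v=z^{-\theta_i}\xi,\qquad\text{respectively}\qquad v=\xi-\tfrac1{2\pi i}\log z.$$
The flat $\BH$-bundle, together with the points $v\ne\infty$ over the punctures, is an open subset $\Pi^+$ of the total family of these surfaces. By the removable singularity theorem, the equivariant maps $p$ are exactly the sections of $\Pi$ contained in $\Pi^+$.

The Poincar\'e metric is a singular metric on the normal bundle of such a section. Integrating its curvature one finds the self-intersection $-m$, where
$$m=\tfrac1{2\pi}{\rm area}(p)+\textstyle\sum\theta_i .$$
Since $p$ is not constant and does not increase distances, $0<m\le\chi+n$. So $p$ is the unique negative section of $\Pi$.

Let $Y\in\sY_x$. The section $p$ is isolated in its surface. Hence the germ at $p$ of the relative Douady space is finite over $\sT$, and its image is analytic. This image lies in $\sY_x$ since $\Pi^+$ is open, and by Montel's theorem it contains the germ of $\sY_x$. This proves a).

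Let $J_m\subset\sS\times U$ be the set where $\Pi$ has a section of self-intersection $-m$. On $J_m$ this section varies continuously, for if a limit contained fibres, its horizontal part would be a second negative section. So $I\cap J_m$ is open and closed in $J_m$, and by (D1) it suffices to show that $J_m$ is definable.

On the $j$-th neck the monodromy is $\xi\mapsto e^{2\pi i\phi_j}\xi$ in a suitable flat coordinate, with $\phi_j$ holomorphic in $y$. If it is elliptic we take $\phi_j\in(0,1)$ on $U$. If it is hyperbolic, the Schwarz lemma bounds $|s_j|$ from below on $I$, and we restrict everything to the set where this bound holds. In both cases
$$w_j=s_j^{\phi_j}\quad\text{and}\quad w_j'=s_j^{1-\phi_j}$$
are bounded definable functions. The coordinates $z_j^{-\phi_j}\xi$ and $z_j'^{\,\phi_j}\xi$ trivialize $\Pi$ on the two collars, and across the neck they differ by the factor $w_j$.

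Now we regard $(u,w,w',y)$ as independent complex parameters and pull back the family of stable curves by $s_j=w_jw_j'$. On the neck $z_jz_j'=w_jw_j'$ the ideal sheaf $(z_j,w_j)$ is generated by $1$ on the first collar and by $w_j$ on the second. Using these generators we glue $\sO\oplus(z_j,w_j)$ to the two eigenline bundles of the extended flat bundle on the thick part. The result is a coherent sheaf on a projective family of curves. At the parameter values above its projectivization is $\Pi$.

By the relative version of Serre's theorems, locally on the base this sheaf is the cokernel of a matrix of homogeneous polynomials with holomorphic coefficients. Finitely many such presentations cover the bounded set of parameters in question, so the coefficients are definable functions of $(Y,y)$. The existence of a line subbundle of given degree is a constructible condition on the coefficients, by Chevalley's theorem for the relative Quot scheme. Hence $J_m$ is definable.
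\end{proof}

The sets $H(Y)$ are not uniformly bounded for $Y\in\sS$. The next estimate will serve instead.

\begin{lemma}\label{neck}
Fix a chart, a set $J$ of necks and a positive lower bound for the $|s_j|$ with $j\notin J$. Then for all such $Y$ and all $y\in H(Y)$
$$\psi(y)\le C+C\sum_{j\in J}\log^+\frac1{|t_{\gamma_j}(y)^2-4|}.$$
\end{lemma}
\begin{proof}
Unitary characters are bounded, so let $p$ be an equivariant map. A fixed loop is composed of boundedly many arcs of bounded length and of arcs crossing a neck $j\in J$. Let $o,o'\in\BH$ be the images under $p$ of the ends of a crossing arc. We have to bound their distance. Write $\Delta=t_{\gamma_j}(y)^2-4$.

Both points are moved a bounded distance by $\gamma_j$. If $\gamma_j$ is elliptic, they therefore lie within $C+\log^+(1/|\Delta|)$ of its fixed point. If $\gamma_j$ is hyperbolic, its translation length is at most $2\pi^2/\log(1/|s_j|)$, the length of the core of the neck. The crossing arc has length at most $C+2\log^+\log(1/|s_j|)$, and this is bounded by $C+\log^+(1/|\Delta|)$.
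\end{proof}

\section{Limits of Galois orbits}\label{limits}
\begin{definition}
Let $W\subset X$ be closed and irreducible over $\Q$. A probability measure $\mu$ on $W(\C)$ with $\int\psi\,d\mu<\infty$ is \emph{arithmetic} if
\begin{equation}\label{smyth}
\int\log|P|\,d\mu\ge0\quad\text{for all $P\in\Z[t]$ with $P|_W\ne0$.}
\end{equation}
We put $\sY(\mu)=\{Y\in\sT;\ \supp\mu\subset H(Y)\}$. We call $(W,\mu)$ a \emph{Hodge pair} if $\mu$ is arithmetic, $\sY(\mu)\neq\emptyset$ and $W$ contains a uniformizing character.
\end{definition}

If $\Gamma$ has a modular embedding, the Galois orbit of $x$ with its uniform measure is a Hodge pair, and $Y\in\sY(\mu)$. The group $\Mod$ acts on Hodge pairs.

By \eqref{smyth} proper subvarieties of $W$ defined over $\Q$ have measure zero. So for a Hodge pair $\sY(\mu)$ is the intersection of the $\sY_x$ for $x\in W^\circ\cap\supp\mu$. It is analytic, and $\sY(\mu)\cap\sS$ is definable.

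\begin{lemma}\label{null}
If $\mu$ is arithmetic and $d=\dim W$, then definable subsets of $W(\R)$ of dimension $<d$ have measure zero.
\end{lemma}
\begin{proof}
This is the usual construction of an auxiliary polynomial. By (D1) it suffices to consider the image $Z$ of $[-1,1]^{d-1}$ under a map $\iota$ which is holomorphic and bounded on the polydisc of radius $3$. At least $ck^d$ monomials of degree $\le k$ are linearly independent on $W$, for some $c>0$. They have at least $\exp(ck^{d+1})$ combinations $P$ with integral coefficients in $[0,e^k]$.

Fix a large number $a$. The Taylor coefficients of $P\circ\iota$ are bounded by $e^{Ck}$. If we record those of order $<ak$ with precision $e^{-ak}$, there are $\exp(O_a(k^d))$ possibilities. So for large $k$ the difference of two combinations is a polynomial $P\in\Z[t]$ with $P|_W\ne0$, with $\log|P|\le(C-a)k$ on $Z$ and with $\log|P|\le Ck(1+\psi)$ everywhere. Here $C$ does not depend on $a$. Now \eqref{smyth} gives $a\mu(Z)\le C$.
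\end{proof}

\begin{proposition}\label{compact}
Let $(W_k,\mu_k)$ be Hodge pairs with $\sY(\mu_k)\cap\sS\ne\emptyset$. After passing to a subsequence there is a Hodge pair $(W,\mu)$ such that $\mu_k\to\mu$ weakly and, for all $k$,
$$W_k\subset W\quad\text{and}\quad\sY(\mu_k)\cap\sS\subset\sY(\mu).$$
\end{proposition}
\begin{proof}
Choose a subsequence for which the Zariski closure $W$ of $\bigcup W_k$ is minimal. Then $W$ is irreducible over $\Q$, and a proper closed subset contains only finitely many $W_k$. Choose $Y_k\in\sY(\mu_k)\cap\sS$. We may assume that these points lie in one chart, and that each $s_j$ either tends to $0$ or stays away from $0$.

\begin{claim}\label{uniform}
$\psi$ is uniformly integrable with respect to the $\mu_k$.
\end{claim}
\begin{proof}
Let $t$ be the trace of a neck with $s_j\to0$, and let $\Delta=t^2-4$. By Lemma~\ref{neck} it suffices to show that $\log|\Delta|$ is uniformly integrable. The measures $\nu_k=t_*\mu_k$ are supported on intervals which shrink to $[-2,2]$. Let $\nu$ be the limit of a subsequence. Writing $t=z+z^{-1}$ one has
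$$\prod_{1\le a<b\le m}(z^{b-a}-z^{a-b})^2=\Delta^{m(m-1)/2}S_m(t),$$
where $S_m$ is an integral polynomial with all roots in $[-2,2]$. By Hadamard's bound for the Vandermonde determinant, the product has absolute value at most $m^m$ for $|z|=1$.

Since $W_k$ contains a uniformizing character, neither $\Delta$ nor $S_m$ vanishes identically on it. So $\log|\Delta|$ and $\log|S_m|$ have non-negative integrals for $\nu_k$, and by upper semicontinuity for $\nu$. Letting $m\to\infty$ we find
$$0\ge\int\log|\Delta|\,d\nu\ge\limsup\int\log|\Delta|\,d\nu_k\ge\liminf\int\log|\Delta|\,d\nu_k\ge0.$$
Convergence of these integrals implies uniform integrability.
\end{proof}

By Claim~\ref{uniform} a subsequence of the $\mu_k$ converges to a probability measure $\mu$ with $\int\psi\,d\mu<\infty$, and \eqref{smyth} passes to the limit. So $\mu$ is arithmetic on $W$. It is supported on $W(\R)$.

Assume that for infinitely many $k$ there is some $Y'_k\in\sY(\mu_k)\cap\sS$ outside of $\sY(\mu)$. Cover $W^\circ(\R)$ by countably many sets $U$ as in Proposition~\ref{definable}. The boundaries of the sets $H(Y'_k)\cap U$ in $U$ belong to a definable family and have dimension $<\dim W$. Along a diagonal subsequence their closures converge, for every $U$, to a possibly empty set $B_U$. By (D2) and Lemma~\ref{null} the $B_U$ have measure zero. So
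$$E=(W^\circ\cap\supp\mu)\setminus\textstyle\bigcup B_U$$
is dense in $\supp\mu$.

A point $x\in E$ has a connected neighborhood which for large $k$ avoids the boundary of $H(Y'_k)$. For large $k$ this neighborhood has positive $\mu_k$-measure, so it meets $H(Y'_k)$ and is therefore contained in it. Thus $Y'_k\in\sY_x$ for large $k$. But $\sY(\mu)\cap\sS$ is the intersection of finitely many of the sets $\sY_x\cap\sS$ with $x\in E$. Hence $Y'_k\in\sY(\mu)$ for large $k$, a contradiction.
\end{proof}

Two pseudo-Anosov elements are \emph{independent} if they have no invariant projective measured lamination in common.

\begin{corollary}\label{group}
Assume that Theorem~\ref{main} fails. Then there are a Hodge pair $(W,\mu)$, a subgroup $G\subset\Mod$ and independent pseudo-Anosov elements $f,f'\in G$ such that $G\cdot\supp\mu$ is bounded and $fW=W$.
\end{corollary}
\begin{proof}
We apply Proposition~\ref{compact} to the Galois orbits attached to infinitely many distinct curves in $\sS$. We obtain a Hodge pair for which the definable set $\sY(\mu)\cap\sS$ is infinite, hence of positive dimension. Among all Hodge pairs and all irreducible components $\sZ$ of $\sY(\mu)$ we choose one with $\dim\sZ$ maximal.

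Only finitely many translates $h\sZ$ meet $\sS$. Otherwise Proposition~\ref{compact}, applied to the corresponding translates of $(W,\mu)$, would give some $\sY(\mu')$ which contains infinitely many of them. By maximality they would be irreducible components of $\sY(\mu')$, whereas only finitely many components meet $\sS$.

So the image of $\sZ$ in $M_{q,n}$ is closed, analytic and definable. By (D3) it is algebraic. A finite covering $B$ of a curve in this image carries a non-isotrivial family of pointed curves, and we can choose the classifying map $\widetilde B\to\sT$ with values in $\sZ$. Let $G$ be the monodromy group and let $Y$ be a point in the image of $\widetilde B$. Then
\begin{equation}\label{orbit}
G\cdot Y\subset\sY(\mu).
\end{equation}
After a translation we may assume that $Y\in\sS$.

By Shiga \cite{Sh97} the group $G$ is infinite and irreducible. It is not virtually cyclic, since $\sT$ is a bounded domain and bounded holomorphic functions on an abelian covering of an algebraic curve are constant \cite{LS84}. Such a group contains independent pseudo-Anosov elements $f,f'$ \cite{Iv92}.

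Finally we replace $(W,\mu)$ by a Hodge pair satisfying \eqref{orbit} with $\dim W$ maximal. Then $G\cdot\supp\mu\subset H(Y)$ is bounded. The translates of $(W,\mu)$ by the $f^k$ satisfy \eqref{orbit}, and so does a limit $(W',\mu')$ as in Proposition~\ref{compact}. Hence $f^kW=W'$ for infinitely many $k$, and a power of $f$ preserves $W$.
\end{proof}

\section{Green functions of pseudo-Anosov maps}\label{green}
For functions on $X(\C)$ we use the norm $\|\varphi\|=\sup|\varphi|/(1+\psi)$.

\begin{definition}
A \emph{Green function} is a limit in this norm of functions $N_k^{-1}\log^+|P_k|$, with $P_k\in\Z[t]$ and $N_k>0$.
\end{definition}

A Green function $\Lambda$ is continuous. Near a point with $\Lambda>0$ it is a uniform limit of the functions $N_k^{-1}\log|P_k|$, where the $P_k$ have no zeros. So it is pluriharmonic on every complex submanifold of $\{\Lambda>0\}$. For $h\in\Mod$ the function $\Lambda\circ h$ is again a Green function.

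The next proposition is a version of the uniformity of locally constant cocycles over substitutions, due to Lenz \cite{Le02}. We need an estimate which is also uniform at infinity in $X$.

\begin{proposition}\label{pA}
Every pseudo-Anosov element has a power $f$, with dilatation $\kappa$, for which there is some $\gamma\in\pi$ such that
$$\Lambda_f=\lim_{k\to\infty}\kappa^{-k}\log^+|t_{f^k\gamma}|$$
exists in the norm $\|\cdot\|$. For each $\delta\in\pi$ one has $\limsup\kappa^{-k}\log^+|t_{f^k\delta}|\le C_\delta\Lambda_f$.
\end{proposition}
\begin{proof}
We use a standard Markov partition (see \cite{FLP}), regarding the marked points as singular. A power $f$ fixes a regular point and its half leaves. Let $J$ be an arc of the contracting leaf which starts at this point and ends where some expanding separatrix first meets it. Then $f(J)\subset J$. The first returns of the expanding leaves to $J$ decompose the surface into rectangles.

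The oriented rectangles are our \emph{letters} $a$. They have lengths $|a|$, and they define loops based at $J$ which generate $\pi$. The image of $a$ under $f$ is a word $f(a)$ of total length $\kappa|a|$. Call a word \emph{admissible} if each subword of two letters is read along some leaf. The words $f^j(a)$ are admissible. Since all leaves are dense, after taking a further power each $f(a)$ contains every admissible word of two letters or its inverse. We choose a non-empty word $\gamma$ all of whose powers are admissible, by following a leaf until a letter repeats.

Let $x\in X(\C)$. Choose a representation $\rho$ with character $x$ and a point $o$ of hyperbolic $3$-space, and put
$$D_k(w)={\rm dist}\big(o,\rho(f^kw)o\big),\qquad \beta_k=\max_a\frac{D_k(a)}{\kappa^k|a|}.$$
We can achieve $\beta_0\le C(1+\psi(x))$. Indeed, the infimum over $\rho$ of the largest matrix norm of the $\rho(a)$ is a semi-algebraic function of $x$. It is bounded on compact sets \cite{Ne85}, and so it has polynomial growth.

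By the triangle inequality $D_k(w)\le\kappa^k|w|\beta_k$ for all words. So the $\beta_k$ decrease to a limit $\beta$. Choose a letter $a$ at which the maximum $\beta_{k+1}$ is attained. For an admissible word $bc$, the triangle inequality applied to $f(a)=w(bc)^{\pm1}w'$ gives
$$D_k(bc)\ge\kappa^k|bc|\beta_k-\eta_k,\qquad\text{where }\ \eta_k=\kappa^{k+1}|a|(\beta_k-\beta_{k+1}).$$
Hence $D_k(b)\ge\kappa^k|b|\beta_k-\eta_k$ and $D_k(b)+D_k(c)-D_k(bc)\le\eta_k$.

Recall the following property of hyperbolic space, which holds with an absolute constant $C_0$. Suppose that at each vertex of a broken geodesic the defect in the triangle inequality is at most $\eta$, and that all sides have length at least $\eta+C_0$. Then the distance of the end points is at least the total length, minus $\eta+C_0$ for each side. For admissible $w$ we obtain
\begin{equation}\label{broken}
\beta_k\ \ge\ \frac{D_k(w)}{\kappa^k|w|}\ \ge\ \beta_k-C(\beta_k-\beta_{k+1})-C\kappa^{-k}.
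\end{equation}
If some side is too short, then \eqref{broken} holds as well, since for large $C$ the right hand side is negative. The constant does not depend on $x$.

Taking $w=f^j(a)$ and letting $j\to\infty$ one finds
$$\beta_{k+1}-\beta\le(1-C^{-1})(\beta_k-\beta)+\kappa^{-k}.$$
So $\beta_k-\beta\le C\vartheta^k(1+\psi(x))$ for some $\vartheta<1$. Taking $w=\gamma^j$ and letting $j\to\infty$, the translation length of $\rho(f^k\gamma)$ is
$$\kappa^k|\gamma|\,\big(\beta+O(\vartheta^k(1+\psi(x)))\big).$$
Translation lengths differ from $2\log^+|{\rm trace}|$ by a bounded amount. So the limit exists in norm and $\Lambda_f(x)=|\gamma|\beta/2$. The last assertion follows from $D_k(\delta)\le\kappa^k|\delta|\beta_k$.
\end{proof}

\section{Green functions of height zero}\label{zero}
In this section $\mu$ is an arithmetic measure on $W$, and $d=\dim W$. The following statement plays the role of the Bogomolov property for subvarieties of tori.

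\begin{proposition}\label{bogomolov}
Let $\Lambda_1,\dots,\Lambda_l$ be Green functions which vanish on $\supp\mu$. Let $\Omega$ be a connected component of the set of smooth points of $W(\C)$ where all $\Lambda_i$ are positive. Then the $\Lambda_i|_\Omega$ span a real vector space of dimension at most $2d$.
\end{proposition}

Let $\sQ$ be the set of functions $\frac1{2M}\log(1+\sum|Q_j|^2)$, with $M$ a positive integer and with finitely many $Q_j\in\Z[t]$. It is stable under sums and positive rational multiples. Its closure for $\|\cdot\|$ is also stable under maxima, and it contains the Green functions. We write $dd^c=\frac i\pi\partial\bar\partial$.

\begin{lemma}\label{zhang}
If $u=\varphi+\epsilon\psi$, with $\varphi\in\sQ$ and with $\epsilon>0$ rational, then
$$\int_{W(\C)}u\,(dd^cu)^d\le(d+1)\int u\,d\mu\cdot\int_{W(\C)}(dd^cu)^d.$$
\end{lemma}
\begin{proof}
By homogeneity we may assume that $u=\frac12\log(1+\sum_{j=1}^m|Q_j|^2)$, where the $t_i$ occur among the $Q_j$. So $(1:Q_1:\dots:Q_m)$ embeds $W$ in $\BP^m$. Let $h$ be the height of its closure in $\BP^m_\Z$ for the Fubini--Study metric, and let $\delta=\int(dd^cu)^d$ be its degree. Then $h$ is the sum of $\int u\,(dd^cu)^d$ and the height of the hyperplane section at infinity. The latter is non-negative \cite{BGS94}.

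Let $c<h/((d+1)\delta)$. By the arithmetic Hilbert--Samuel formula \cite[Theorem 1.4]{Zh95} and Minkowski's theorem, for large $k$ there is an integral form of degree $k$ which is non-zero on $W$ and has sup norm at most $e^{-ck}$ there. It gives $P\in\Z[t]$ with $P|_W\ne0$ and $\log|P|\le k(u-c)$ on $W(\C)$. By \eqref{smyth} one has $c\le\int u\,d\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{bogomolov}]
Write $\Lambda=(\Lambda_1,\dots,\Lambda_l)$. For $x\in\Omega$ let $E_x\subset\C^l$ be the image of the tangent space under the holomorphic forms $\partial\Lambda_i$. Let $r\le d$ be the maximal dimension of $E_x$.

The Euclidean norm $|\Lambda|$ is a limit of maxima of non-negative combinations of the $\Lambda_i$. So there are $\varphi_k\in\sQ$ which converge to $|\Lambda|$ in norm. Put
$$\delta_j(k)=\int_{W(\C)}(dd^c\varphi_k)^j\wedge(dd^c\psi)^{d-j}.$$
This is the intersection number $L_k^j\cdot A^{d-j}$, where $L_k$ and $A$ are the nef $\Q$-divisors at infinity defined by $\varphi_k$ and $\psi$ on the closure of the graph of the $Q_j$. Since $\varphi_k\le C(1+\psi)$, the divisor $CA-L_k$ is effective. So the $\delta_j(k)$ are bounded.

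\begin{claim}\label{degree}
For $j>r$ one has $\delta_j(k)\to0$.
\end{claim}
\begin{proof}
Assume the contrary. Then there are a rational $\eta>0$ and some $k$ with
$$\delta_j(k)>j\eta\,\delta_{j-1}(k)\quad\text{and}\quad\varphi_k\le\textstyle\sum\Lambda_i+\frac\eta4(1+\psi).$$
The geometric components of $W$ are conjugate, so they have the same intersection numbers. In the one containing $\Omega$ we take a general linear section $W'$ of dimension $j$ which meets $\Omega$. On its closure $L_k^j>j\eta L_k^{j-1}A$. By Siu's criterion \cite[Theorem 2.2.15]{La04} the divisor $L_k-\eta A$ is big there. So one finds $m>0$ and a regular function $F\neq0$ on $W'$ with
$$\tfrac1m\log|F|\le\varphi_k-\eta\psi+C.$$
Let $P$ be a polynomial which vanishes on the singular loci of $W$ and $W'$, but not on all of $W'$. For small $\eta'>0$ the function
$$v=\tfrac1m\log|F|+\eta'\log|P|+\tfrac\eta2\psi-\textstyle\sum(\Lambda_i+\Lambda_i^{-1})$$
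on $W'\cap\Omega$ tends to $-\infty$ at infinity and at the boundary. So it has a maximum, at a smooth point of $W'$.

Near this point $\Lambda$ is the real part of a holomorphic map of rank at most $r<j$. Hence there is a non-constant holomorphic disc in $W'$ through the point on which $\Lambda$ is constant. On this disc $v$ is the sum of a subharmonic function and of $\frac\eta2\psi$, which is subharmonic and not harmonic. This contradicts the maximum principle.
\end{proof}

We apply Lemma~\ref{zhang} to $u=\varphi_k+\epsilon\psi$, with $\epsilon<1$, and let $k\to\infty$. By Claim~\ref{degree} the upper limit of $\int(dd^cu)^d$ is at most $C\epsilon^{d-r}$. Since $\Lambda$ vanishes on $\supp\mu$, the integral $\int u\,d\mu$ tends to $\epsilon\int\psi\,d\mu$. On the left hand side we keep one of the non-negative terms. As Monge--Amp\`ere products are continuous under locally uniform convergence, we get
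$$\epsilon^{d-r}\int_\Omega|\Lambda|\,(dd^c|\Lambda|)^r\wedge(dd^c\psi)^{d-r}\le C\epsilon^{d-r+1}.$$
So the integral is zero. This means that $r>0$ and that the Levi form of $|\Lambda|$ has rank $<r$ on $\Omega$. This form is the pullback under $\partial\Lambda$ of the Hessian of the Euclidean norm, which is semi-positive with kernel $\C\cdot\Lambda(x)$. Therefore $\Lambda(x)\in E_x$ whenever $\dim E_x=r$.

On a small ball where the rank is $r$ we write $\Lambda=\lambda+\bar\lambda$ with $\lambda$ holomorphic. The class of $\lambda(x)+\overline{\lambda(y)}$ in $\C^l/E_x$ is holomorphic in $x$ and anti-holomorphic in $y$. It vanishes for $x=y$, hence identically. So $\overline{\lambda(y)}-\overline{\lambda(x)}\in E_x$, and $\Lambda(y)\in E_x+\overline{E_x}$. We fix $x$. By analytic continuation $\Lambda(\Omega)$ lies in this subspace, whose dimension is at most $2d$.
\end{proof}

\section{Lengths of laminations}\label{lengths}
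We refer to \cite{CB88} for geodesic laminations. The next lemma rests on the fact that the length function is extremely close to a linear one near a filling lamination. For the punctured torus this was observed by McShane and Rivin \cite{MR95}.

\begin{lemma}\label{recurrence}
Let $\Sigma$ be a hyperbolic surface of finite area, and let $f$ be a pseudo-Anosov class with attracting and repelling laminations $\sF^+$ and $\sF^-$. Let $\sG\neq0$ be a compactly supported measured lamination proportional to neither of them. Then the sequence of lengths $\ell_\Sigma(f^k\sG)$ satisfies no linear recurrence with constant coefficients.
\end{lemma}
\begin{proof}
A recurrence is inherited by arithmetic progressions, so we may replace $f$ by a power and $\sG$ by an iterate. Write $\sG_k=f^k\sG$. These laminations converge projectively to $\sF^+$. Let $\lambda$ be a Hausdorff limit of a subsequence of their supports. It consists of $\sF^+$ and of some diagonals of the complementary regions, which are ideal polygons with at most one puncture. There are finitely many such laminations, so we may assume that $f$ preserves $\lambda$.

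On long segments of leaves of $\lambda$ the length is comparable to the transverse measure of $\sF^-$, which $f$ multiplies by the dilatation. So we may also assume that $f$ stretches all long segments of $\lambda$ by a factor at least $3$.

Let $T$ be large, and suppose that in the universal covering each segment of length $T$ of $\sG_k$ stays within distance $1$ of a leaf of $\lambda$. The lift of $f$ is a quasi-isometry, and geodesics which stay at a bounded distance approach each other exponentially away from the ends. So the same property holds for $\sG_{k+1}$ with $2T$ in place of $T$. By the choice of $\lambda$ it holds for some $k$. Consequently every unit segment of $\sG_k$ lies within
$$\delta_k=C\exp(-c\,2^k)$$
of a unit segment of $\lambda$, for some $c>0$.

Complete $\lambda$ to a maximal lamination and consider Thurston's horocyclic foliation \cite{Th86}. Near $\lambda$ its transverse measure is locally $|db|$, where $b$ is a $1$-Lipschitz function which restricts to an arc length parameter on each leaf of $\lambda$. Let $U$ be a thin train track neighborhood of $\lambda$ and let $\hat U$ be its orientation double covering. Then $db$ is a closed form on $\hat U$. For large $k$ the oriented lift of $\sG_k$ defines a class $[\sG_k]\in H_1(\hat U,\R)$. We put
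$$I_k=\tfrac12\langle db,[\sG_k]\rangle\quad\text{and}\quad\epsilon_k=\ell_\Sigma(\sG_k)-I_k.$$
The complement of $U$ consists of one disc or punctured disc in each complementary region of $\lambda$. So $f$ is represented by a homeomorphism preserving $\lambda$ and $U$. For large $k$ the image of $\sG_k$ is homotopic inside $U$ to $\sG_{k+1}$, since both follow the same leaves of $\lambda$ closely. Thus $[\sG_{k+1}]=f_*[\sG_k]$, and by the Cayley--Hamilton theorem $I_k$ satisfies a linear recurrence.

Along a unit segment of $\sG_k$ the function $b$ increases by at most $1$ and by at least $1-2\delta_k$. So $0\le\epsilon_k\le2\delta_k\ell_\Sigma(\sG_k)$, and $\epsilon_k$ decays faster than any exponential. If the lengths satisfied a recurrence, so would the $\epsilon_k$, and hence $\epsilon_k=0$ for large $k$.

Then $b$ would be an arc length parameter on the leaves of $\sG_k$ too. But some leaf of $\sG_k$ crosses a leaf of $\sF^+$ transversally. Take a point shortly before the crossing on one leaf, and a point shortly after it on the other. The values of $b$ at these points differ by more than their distance, a contradiction.
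\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume the contrary, and choose $(W,\mu)$, $G$, $f$ and $f'$ as in Corollary~\ref{group}. We replace $f'$ by a power to which Proposition~\ref{pA} applies. The Green functions
$$\Lambda_k=\Lambda_{f'}\circ f^{-k},\qquad k\in\Z,$$
vanish on $\supp\mu$, because $G\cdot\supp\mu$ is bounded.

Let $x\in W$ be the uniformizing character of a lattice $\Gamma$. Let $R\subset W(\R)$ be the set of uniformizing characters in $W$ with the same orders $m_i$. The corresponding representations form a union of connected components of the real algebraic set where the $t_{c_i}^2$ are prescribed. So $R$ is semi-algebraic, and $fR=R$.

Choose a torsion free characteristic subgroup of finite index in $\Gamma$. For $y\in R$ it defines a hyperbolic surface $\Sigma_y$. The classes $f$ and $f'$ lift to independent pseudo-Anosov classes of this surface, with the same dilatations. In fact the covering is ramified over every orbifold point, so that quadratic differentials with simple poles there become regular.

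Let $\kappa$ be the dilatation and $\sG$ the attracting lamination of the lift of $f'$. For every closed geodesic $\delta$ the currents $\kappa^{-k}f'^k\delta$ converge to a positive multiple of $\sG$ (see \cite{Uy15}). So the last assertion of Proposition~\ref{pA} shows that $\Lambda_{f'}>0$ on $R$. In particular the element $\gamma$ used there is hyperbolic in $\Gamma$, and for some constant $c>0$
\begin{equation}\label{length}
\Lambda_k(y)=c\cdot\ell_{\Sigma_y}(f^k\sG)\qquad\text{for all }y\in R.
\end{equation}

At a point $y\in R$ the variety $W(\C)$ has finitely many local branches. Any finite set of the $\Lambda_k$ is positive near $y$. By Proposition~\ref{bogomolov} the germs of all the $\Lambda_k$ on one branch span a space of dimension at most $2d$. So their germs on $R$ at $y$ span a finite dimensional space.

The set $R$ is a finite union of connected real analytic manifolds. The $\Lambda_k$ are analytic on them, since $X$ is smooth at irreducible characters. By the identity theorem the $\Lambda_k|_R$ span a finite dimensional space. Composition with $f^{-1}$ is an endomorphism of this space which maps $\Lambda_k$ to $\Lambda_{k+1}$. So the numbers $\Lambda_k(x)$ satisfy a linear recurrence. By \eqref{length} this contradicts Lemma~\ref{recurrence}.
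\end{proof}

\section{Cone angles on a fixed curve}\label{angles}
Fix $Y\in\sT$, and let $\Theta$ be the convex set of all $\theta\in[0,1)^n$ with $\sum\theta_i<\chi$. For $\theta\in\Theta$ there is a unique conformal hyperbolic metric on $Y$ with cone angles $2\pi\theta_i$ at the marked points \cite{He62}. Let $U\subset H(Y)$ be the set of characters of lifts of the holonomies of these metrics, and let $\alpha:U\to\Theta$ record the angles. For $x\in U$ the monodromy of $c_i$ is, up to a sign $\varepsilon_i(x)$, unipotent or conjugate to the standard lift of the rotation by $2\pi\alpha_i$. So $t_{c_i}=2\varepsilon_i\cos\pi\alpha_i$.

\begin{lemma}\label{open}
$U$ is open in $H(Y)$, the signs $\varepsilon_i$ are locally constant, and $\alpha$ is continuous and proper.
\end{lemma}
\begin{proof}
Let $p$ be a non-constant equivariant map. Let $\alpha_i\ge0$ be its exponents at the marked points, and let $b$ be the number of its branch points in $Y_0$. By Gauss--Bonnet
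$$\tfrac1{2\pi}{\rm area}(p)=\chi-\textstyle\sum\alpha_i-b.$$
Along a convergent sequence of characters we may assume that the maps and the representations converge. The areas converge, by the Schwarz lemma and dominated convergence. The classes of the $\alpha_i$ in $\R/\Z$ converge too, since they are rotation numbers.

If the limit lies in $U$, then even the fractional parts of the $\alpha_i$ converge. At a cusp this holds since elliptic elements close to $\xi\mapsto\xi+1$ rotate by a small positive angle. So $b$ and the integral parts of the $\alpha_i$ are eventually zero. This gives openness and continuity.

Conversely, suppose that the sequence lies in $U$ and that its angles converge to $\theta\in\Theta$. The limit map has area $2\pi(\chi-\sum\theta_i)>0$, and its exponents lie in $\theta_i+\Z_{\ge0}$. So they are equal to $\theta_i$, and $b=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{linear}]
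Let $\Theta_D$ be the set of vectors $(1/m_i)\in\Theta$ for which a) holds. Call a rational affine subspace \emph{good} if all vectors $(1/m_i)\in\Theta$ on it lie in $\Theta_D$.

It suffices to show that every sequence $\theta_k\in\Theta_D$ has a subsequence in a good subspace. In fact, let $A$ be the smallest finite union of affine subspaces containing $\Theta_D$. Each of its components contains a sequence in $\Theta_D$ all of whose subsequences span that component. So the components are rational and good.

Let $x_k$ be the characters belonging to $\theta_k$. We may assume that their signs $\varepsilon_i$ and their degree $D'\le D$ over $\Q^{\rm ab}$ are constant. Consider the Chow form $\prod(v_0+\sum v_it_i(x'))$ of the $D'$ conjugates $x'$ of $x_k$ over $\Q^{\rm ab}$. Its coefficients are cyclotomic integers. All their conjugates are bounded, since $H(Y)$ is compact. By Loxton's theorem \cite{Lo72} they are sums of a bounded number of roots of unity, and we may assume that these numbers do not depend on $k$.

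We collect these roots of unity in a torsion point $\zeta_k$ of a compact torus $(S^1)^M$, adding $e^{\pi i\theta_{k,1}},\dots,e^{\pi i\theta_{k,n}}$ as the first $n$ coordinates. For any $z\in(S^1)^M$ the same sums of coordinates define a form $\Phi_z$. Let $Z$ be the set of $z$ for which $\Phi_z$ is the Chow form of $D'$ points of $H(Y)$, each of them with $t_{c_i}=\varepsilon_i(z_i+z_i^{-1})$. This set is closed and contains the Galois orbits of the $\zeta_k$.

After passing to a subsequence, the $\zeta_k$ lie in a torsion translate $T$ of a subtorus, and no subsequence lies in a smaller one. By the equidistribution of torsion points \cite{Bi97}, the set $Z$ contains $T$ and its Galois conjugates. The preimage of the projection of $T$ to $(S^1)^n$ under $\theta\mapsto e^{\pi i\theta}$ is a locally finite union of rational affine subspaces. We may assume that one of them, say $A'$, contains all $\theta_k$. Choose a map $z:A'\to T$, given by rational affine functions in the arguments, with $z(\theta)_i=e^{\pi i\theta_i}$ and passing through one of the $\zeta_k$ at $\theta=\theta_k$.

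Consider the set of $\theta\in A'\cap\Theta$ for which one of the points of $\Phi_{z(\theta)}$ lies in $U$ and has angles $\theta$ and signs $\varepsilon_i$. It is not empty. By Lemma~\ref{open} it is closed. It is also open, since $t_{c_i}$ and $\varepsilon_i$ determine $\alpha_i$. Hence it is all of $A'\cap\Theta$.

For $\theta=(1/m_i)\in A'\cap\Theta$ the point $z(\theta)$ is torsion. So the uniformizing character, as a point of $\Phi_{z(\theta)}$, is integral and of degree at most $D'$ over $\Q^{\rm ab}$. Its conjugates lie in $H(Y)$, since those of $z(\theta)$ lie in $Z$. Thus $A'$ is good.
\end{proof}

\section{Examples and comments}\label{examples}
\noindent{\bf i)} For $(q,n)=(0,3)$ all hyperbolic triples of orders occur \cite{CW90}, and one can take $A=\R^3$ in Theorem~\ref{linear}. Pulling back along a fixed Belyi map gives infinite families on other curves, whose angles lie in proper subspaces.\\[.1cm]
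{\bf ii)} The number of marked points has to be fixed. Every curve over $\bar\Q$ is birational to a Teichm\"uller curve \cite{EM12}.\\[.1cm]
{\bf iii)} Integrality alone does not suffice. There are infinitely many lattices of one signature whose traces are totally real algebraic integers \cite{SSW00}. Geometric origin alone does not suffice either. Double coverings of the base of the Legendre family give non-isotrivial families of elliptic curves over infinitely many four-punctured spheres.\\[.1cm]
{\bf iv)} The splitting criterion of \cite{MV10} is invariant under ${\rm Aut}(\C)$. So Theorem~\ref{main} shows that for every Kobayashi geodesic $Y_0\to\sA_g$ the moduli point of $Y_0$ is defined over a number field depending only on $(q,n)$. This includes the compact case.\\[.2cm]
Our arguments leave two questions open.
\begin{itemize}
\item[1)] Is the degree of the trace field over $\Q^{\rm ab}$ bounded in terms of $(q,n)$? If so, Theorems~\ref{main} and~\ref{linear} describe all lattices of a given type with a modular embedding by a finite list of curves and affine subspaces.
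\item[2)] Can the number of curves in Theorem~\ref{main} be bounded effectively?
\end{itemize}

\end{document}
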